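\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Global Controllability of Isotropic Fully Nonlinear Parabolic PDEs with Localized Inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that isotropic fully nonlinear uniformly parabolic equations are globally approximately controllable, in any time and from any nonempty open set. The nonlinearity need not be convex or differentiable, so the result covers the Pucci equations. The comparison principle shows that the changes of state which can be produced in arbitrarily short time may be added to one another. A determinant estimate for non-intersecting diffusions shows that these changes include all smooth radial profiles centered in the control region. No unique continuation property is needed.

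If the nonlinearity is differentiable at the origin with a H\"older remainder, we obtain exact null controllability for all initial states in any time. Both results also hold for Dirichlet inputs on an arbitrary open part of the boundary.
\end{abstract}

\section{Introduction}

Whether a diffusion can be steered by acting on a small part of its domain is a basic question of PDE control. For linear equations with regular coefficients, approximate controllability follows from unique continuation, and null controllability from Carleman estimates \cite{LR95,FI96}. Fixed point arguments extend these facts to semilinear equations with Lipschitz \cite{FPZ95} or slightly superlinear \cite{FZ00,DFGZ02} lower order terms. Stronger growth can rule out global controllability in short time \cite{FZ00,PZ12}.

Much less is known when the principal part is nonlinear. \textit{This paper concerns fully nonlinear equations $u_t=F(D^2u,Du,u)+h$, where the input $h$ is supported in an arbitrarily small open set and the data are arbitrarily large.} The main examples are Bellman and Isaacs equations, in particular those given by the Pucci operators. They govern value functions under uncertain volatility, with $h$ in the role of a localized running reward.

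In \cite{LZ12} and \cite{FLTM23} local null controllability is proved for quasilinear equations whose diffusion depends on the state and on its gradient, respectively. The authors of \cite{FLTM23} point to the global problem as a difficult open one. In \cite{CL23} approximate null controllability is studied for a class of quasilinear equations in divergence form. These works rest on Carleman estimates for a linearized equation, and none of them allows a nonlinear dependence on the Hessian.

For fully nonlinear equations this route meets a serious obstacle. The principal coefficients of the linearization are in general only bounded and measurable, and in dimension $n\ge3$ unique continuation can fail even for H\"older coefficients \cite{Pli63}. Unique continuation for the nonlinear equation was proved in \cite{ArS11} (elliptic case) and \cite{BG26} (parabolic case) when $F$ is $C^{1,1}$ near the origin. As noted in \cite{ArS11}, this excludes the Pucci operators. Since these operators are positively homogeneous, smallness of the data does not help. We know of no published result, local or global, on their controllability from an interior subdomain.

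A different method, due to Agrachev and Sarychev \cite{AS05}, enlarges the set of controlled directions step by step by means of large and short inputs; see also \cite{GHM18,Ner21}. In these works the inputs are spread over the whole domain, and the new directions come from polynomial nonlinearities. We borrow the idea of successive enlargement, but what we enlarge is the control region.

\textit{We show that every isotropic uniformly parabolic equation is globally approximately controllable in any time from any open set} (Theorem~\ref{thm:main}). This extends the approximate controllability of the Lipschitz semilinear heat equation \cite{FPZ95} to nonlinearities of second order. The argument has four parts.

In Section~\ref{sec:frame} we introduce \emph{jumps}, the changes of state that can be realized in arbitrarily short time. We show that \textit{jumps can be added, although the equation is nonlinear}.

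In Section~\ref{sec:1d} we solve a one-dimensional control problem with bounds that do not depend on the regularity of the coefficients. The tool is the path-switching argument of Karlin and McGregor \cite{KM59}.

In Section~\ref{sec:main} we deduce that \textit{radial functions centered in the control region are jumps}. Their sums are dense in a ball that reaches the boundary, and repeating the argument exhausts the domain.

In Section~\ref{sec:exact} we obtain \textit{global exact controllability to trajectories along which $F$ is differentiable with a H\"older remainder}, and we treat boundary inputs.

We use the following notation. The set $\Omega\subset\R^n$, $n\ge1$, is a bounded connected open set with Lipschitz boundary, and $\omega\subset\Omega$ is open and nonempty. The state space is $X:=\{u\in C(\overline\Omega):u=0\text{ on }\partial\Omega\}$, with the supremum norm $\|\cdot\|$. By $B_R(x)$ we denote an open ball, by $\mathbb S^n$ the symmetric matrices, and by $C_c(O)$ and $C_c^\infty(O)$ the continuous and the smooth functions with compact support in $O$. We write $F[u]:=F(D^2u,Du,u)$. The value of a constant $C$ may change from line to line.

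\section{Jumps of fully nonlinear control systems}\label{sec:frame}

We consider the system
\begin{equation}\label{eq:sys}
u_t=F[u]+h\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega\times[0,T],\qquad u(0)=u_0 .
\end{equation}
The following assumption is in force throughout the paper.
\begin{itemize}
\item[(H1)] The function $F:\mathbb S^n\times\R^n\times\R\to\R$ satisfies $F(0,0,0)=0$. There are $0<\lambda\le\Lambda$ and $K\ge1$ such that, for all arguments and all $M'\ge0$,
\begin{gather*}
\lambda\tr M'\le F(M+M',p,s)-F(M,p,s)\le\Lambda\tr M',\\
|F(M,p,s)-F(M,p',s')|\le K(|p-p'|+|s-s'|).
\end{gather*}
\end{itemize}
Under (H1) the comparison principle holds for viscosity sub- and supersolutions. For $u_0\in X$ and $h\in C(\overline\Omega\times[0,T])$, problem \eqref{eq:sys} has a unique viscosity solution in $C(\overline\Omega\times[0,T])$; see \cite{CIL92,CKLS99}. We denote its value at time $t$ by $S(t,u_0,h)$.

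\begin{definition}
System \eqref{eq:sys} is \emph{approximately controllable from $\omega$ in time $T$} if for all $u_0,u_1\in X$ and $\eps>0$ there is $h\in C_c^\infty(\omega\times(0,T))$ with $\|S(T,u_0,h)-u_1\|\le\eps$.
\end{definition}

We estimate errors by replacing a disturbance with a spatially constant majorant. This standard use of comparison also underlies the input-to-state estimates of \cite{MKK18}.

\begin{proposition}\label{prop:comp}
Let $v\in C(\overline\Omega\times[0,T])$ vanish on $\partial\Omega\times[0,T]$, and let $d\in C([0,T])$ be nonnegative. If $v_t\ge F[v]+h-d(t)$ in the viscosity sense, then
\[
S(t,u_0,h)-v(t)\le q(t):=e^{Kt}\Big(\|u_0-v(0)\|+\int_0^td(s)\,ds\Big).
\]
If $v_t\le F[v]+h+d(t)$, then $S(t,u_0,h)-v(t)\ge-q(t)$.
\end{proposition}

\begin{proof}
We have $q'\ge Kq+d$. Hence $v+q$ is a supersolution of \eqref{eq:sys} in the first case, and $v-q$ is a subsolution in the second.
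\end{proof}

In particular,
\begin{equation}\label{eq:lip}
\|S(t,u_0,h)-S(t,\tilde u_0,\tilde h)\|\le e^{Kt}\Big(\|u_0-\tilde u_0\|+\int_0^t\|h(s)-\tilde h(s)\|\,ds\Big).
\end{equation}
We will often combine Proposition~\ref{prop:comp} with the following consequence of (H1):
\begin{equation}\label{eq:shift}
|F(M+D^2g,\,p+Dg,\,s+g)-F(M,p,s)|\le C\|g\|_{C^2}\qquad\text{for all }(M,p,s).
\end{equation}
This bound holds however large $(M,p,s)$ is.

\begin{definition}
Let $O\subset\Omega$ be open. A function $\varphi\in X$ is an \emph{$O$-jump} if for every $u_0\in X$ and $\eps>0$ there are $t\in(0,\eps]$ and $h\in C_c^\infty(O\times(0,t))$ with
\[
\|S(t,u_0,h)-u_0-\varphi\|\le\eps .
\]
The set of $O$-jumps is denoted by $\J(O)$.
\end{definition}

\begin{proposition}\label{prop:jumps}
Let $O,O'\subset\Omega$ be open.
\begin{itemize}
\item[(i)] $\J(O)$ is closed in $X$, and $\J(O)+\J(O)\subset\J(O)$.
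\item[(ii)] $C_c(O)\subset\J(O)$.
\item[(iii)] If $C_c(O')\subset\J(O)$, then $\J(O')\subset\J(O)$.
\item[(iv)] If $\J(O)=X$, then \eqref{eq:sys} is approximately controllable from $O$ in every time $T>0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Closedness is immediate. Two jumps can be performed one after the other, because the definition covers every initial state.

(ii) By (i) we may take $\varphi\in C_c^\infty(O)$. Let $g\in C_c^\infty(\Omega)$ and $\tau\in(0,1]$. Let $\vartheta$ be smooth and increase from $0$ to $1$, with $\vartheta'\in C_c^\infty(0,\tau)$. Put $h=\vartheta'\varphi$ and $v=g+\vartheta\varphi$. Then $|v_t-F[v]-h|\le C$ with $C$ independent of $\tau$, so Proposition~\ref{prop:comp} gives
\[
\|S(\tau,u_0,h)-u_0-\varphi\|\le(1+e^K)\|u_0-g\|+Ce^K\tau .
\]
Choose first $g$ close to $u_0$, and then $\tau$ small.

(iii) Let $u(t)=S(t,u_0,h)$ with $h\in C_c^\infty(O'\times(0,t^*))$. It suffices to approximate $u(t^*)$ using inputs supported in $O$, in a time arbitrarily close to $t^*$. Put $\sigma=t^*/m$, $t_k=k\sigma$, and $H_k(t)=\int_{t_k}^th(s)\,ds$ for $t\in[t_k,t_{k+1}]$. Then $\|H_k(t)\|_{C^2}\le C\sigma$. By \eqref{eq:shift}, the function $u-H_k$ solves the equation without input, up to an error $C\sigma$. Hence
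\[
\|u(t_{k+1})-H_k(t_{k+1})-S(\sigma,u(t_k),0)\|\le C\sigma^2 .
\]
Set $v_0=u_0$. To obtain $v_{k+1}$ from $v_k$, apply the zero input for time $\sigma$, and then perform the $O$-jump $H_k(t_{k+1})\in C_c(O')$ with error and duration at most $\sigma^2$. By \eqref{eq:lip},
\[
\|v_{k+1}-u(t_{k+1})\|\le e^{K\sigma}\|v_k-u(t_k)\|+C\sigma^2 .
\]
Thus $\|v_m-u(t^*)\|\le C\sigma$, and the total duration is at most $t^*(1+\sigma)$. Let $m\to\infty$.

(iv) Choose $\delta\in(0,T)$ such that $\|S(t,u_1,0)-u_1\|\le\eps$ for $t\le\delta$. Apply the zero input until time $T-\delta$. Then jump to a state within $\eps$ of $u_1$, in time at most $\delta$, and apply the zero input again. By \eqref{eq:lip}, the error at time $T$ is at most $(1+e^{KT})\eps$.
\end{proof}

\section{Controllability of one-dimensional equations}\label{sec:1d}

Fix $0<\rho<R$ and $B\ge1$, and put $L=R-\rho$. For $\tau\in(0,1]$ let $Q=[\rho,R]\times[0,\tau]$. Let $\mathcal A_\tau$ be the class of operators
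\[
\Lc=a\,\partial_r^2+b\,\partial_r+c,\qquad a,b,c\in C^\infty(Q),\quad\lambda\le a\le\Lambda,\quad|b|,|c|\le B .
\]
We use finite-dimensional boundary inputs:
\begin{equation}\label{eq:data}
w(r,0)=0,\qquad w(\rho,t)=\sum_{j=1}^N\xi_jf_j(t),\qquad w(R,t)=0 .
\end{equation}
The aim is to create a prescribed profile while keeping the flux at $r=R$ small at all times.

\begin{proposition}\label{prop:lin}
For every $\varphi\in C_c^\infty(\rho,R)$ there is $C_\varphi>0$ with the following property. For each $\tau\in(0,1]$ there are $N\in\mathbb N$, $A>0$ and $f_1,\dots,f_N\in C_c^\infty(0,\tau)$ such that, for every $\Lc\in\mathcal A_\tau$, some $\xi\in[-A,A]^N$ makes the solution of $w_t=\Lc w$ with data \eqref{eq:data} satisfy
\begin{equation}\label{eq:goal}
\max_{\rho\le r\le R}|w(r,\tau)-\varphi(r)|\le C_\varphi\tau,\qquad\max_{0\le t\le\tau}|w_r(R,t)|\le C_\varphi\tau .
\end{equation}
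\end{proposition}

\begin{proof}
We interpolate at points that almost maximize a determinant, as with Fekete points. In this proof $C$ is independent of $\tau$, $N$ and $\Lc$, while $C_\tau$ and $c_\tau>0$ may also depend on $\tau$.

\emph{Step 1: notation and barriers.}
Let $s=\tau/(6N)$ and $t_j=(3j-1)s$. Choose $f_j\in C_c^\infty((3j-3)s,3js)$ with $0\le f_j\le1$ and $f_j=1$ on $[t_j-s,t_j]$. The supports are disjoint and lie in $(0,\tau/2)$. For $1\le j\le N$ let $\psi_j$ solve $\psi_t=\Lc\psi$ with value $f_j$ at $r=\rho$ and all other data zero. Fix $\Phi\in C_c^\infty(\rho,R)$ with $\Phi\ge|\varphi|$. Let $\psi_0$ and $\Psi$ be the solutions with initial values $\varphi$ and $\Phi$ and zero lateral data. All these functions are smooth on $Q$.

Let $\Gamma$ be the union of the \emph{top} $(\rho,R)\times\{\tau\}$ and the \emph{side} $\{R\}\times(0,\tau)$. For $y\in\Gamma$ put
\[
\ell_y\psi=\psi(y)\ \text{ on the top},\qquad\ell_y\psi=-\psi_r(y)\ \text{ on the side}.
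\]
The function $m(r)=1-e^{-B(R-r)/\lambda}$ satisfies $am''+bm'\le0$, so $e^{Bt}m$ is a supersolution. Moreover $|\Lc\varphi|+|\Lc\Phi|\le Cm$. Comparison gives
\begin{equation}\label{eq:barrier}
|\psi_0-\varphi|+|\Psi-\Phi|\le Ct\,m(r),\qquad0\le\psi_j\le Cm(r)\quad(1\le j\le N).
\end{equation}
Hence $|\ell_y\psi_j|\le C$ on $\Gamma$ for $0\le j\le N$, and
\begin{equation}\label{eq:side}
|\ell_y\psi_0|+|\ell_y\Psi|\le C\tau\quad\text{for $y$ on the side}.
\end{equation}
For points of $\Gamma$ define
\[
D(y_1,\dots,y_N)=\det(\ell_{y_i}\psi_j)_{i,j=1}^N,\qquad D^+(y_0,\dots,y_N)=\det(\ell_{y_i}\psi_j)_{i,j=0}^N,
\]
and let $D^*=\sup|D|<\infty$.

\emph{Step 2: a lower bound for $D^*$.}
Take $y_i=(R,t_i)$. Then $\ell_{y_i}\psi_j=0$ for $j>i$, so the matrix is triangular. To bound its diagonal, let $\nu=(B+L/s)/\lambda$. On $[\rho,R]\times[t_j-s,t_j]$ put
\[
v=e^{-\nu L-B(t-t_j+s)}\Big(e^{\nu(R-r-L(t_j-t)/s)}-1\Big).
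\]
Since $a\nu\ge B+L/s$, we have $v_t\le\Lc v$ wherever $v\ge0$. Also $v\le0$ at $t=t_j-s$ and at $r=R$, and $v\le1$ at $r=\rho$. As $\psi_j\ge0$, the maximum principle gives $v\le\psi_j$. Both functions vanish at $(R,t_j)$, so $\ell_{y_j}\psi_j\ge\nu e^{-\nu L-Bs}\ge e^{-C_\tau N}$. Therefore
\begin{equation}\label{eq:lower}
D^*\ge e^{-C_\tau N^2}.
\end{equation}

\emph{Step 3: non-intersecting paths.}
Extend the coefficients as constants in $r$ outside $[\rho,R]$. From a point $z\in(\rho,R)\times(0,\tau]$, run the diffusion with generator $a\partial_r^2+b\partial_r$ in the direction of decreasing time. Stop it when it reaches the parabolic boundary of $Q$, at a point $Z$, and call it \emph{alive} from its start until then. Let $q\in[e^{-B},e^B]$ be the exponential of the integral of $c$ along the path. The Feynman--Kac formula reads $\psi_j(z)=\mathbb E[q\,g_j(Z)]$, where $g_j$ denotes the data of $\psi_j$ on the parabolic boundary. The supports $I_j$ of the $g_j$ are disjoint. The set $I_0$ lies in $\{t=0\}$, and $I_1,\dots,I_N$ lie on $\{r=\rho\}$ in increasing order of time.

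Take independent paths from distinct points $z_0,\dots,z_N$. Let $\mathcal N$ be the event that no two living paths are at the same place at the same time. Then
\begin{equation}\label{eq:KM}
\det(\psi_j(z_i))_{i,j=0}^N=\mathbb E\Big[\prod_iq_i\cdot\det(g_j(Z_i))_{i,j=0}^N\,;\ \mathcal N\Big].
\end{equation}
Indeed, without the restriction to $\mathcal N$ this follows from independence. On the complement of $\mathcal N$, exchange the continuations of the first pair of paths to meet, breaking ties lexicographically. By the strong Markov property the exchange preserves the law. It also preserves $\prod_iq_i$ and reverses the sign of the determinant, so the complement contributes zero. This is the argument of \cite{KM59}. The same identity holds with the indices restricted to $1,\dots,N$.

Now let $y_0,\dots,y_N\in\Gamma$ be distinct. Number them so that the $k$ side points come first, with times $s_0<\dots<s_{k-1}$, followed by the top points in decreasing order of $r$.

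\emph{Step 4: the case $k\ge1$.}
We claim the following inequality of Hadamard type, familiar for totally positive kernels \cite{Kar68}:
\begin{equation}\label{eq:had}
|D^+(y_0,\dots,y_N)|\le\ell_{y_0}\Psi\cdot|D(y_1,\dots,y_N)| .
\end{equation}
For small $\eta>0$ put $z_i=(R-\eta,s_i)$ if $i<k$, and $z_i=y_i$ otherwise. Let $\mathcal G$ be the event that no path $i$ is alive and in $[R-\eta,R)$ at a time $s_{i'}$ with $i'<\min(i,k)$.

We first show that the complement of $\mathcal G$ contributes $O(\eta^{k+1})$ to \eqref{eq:KM}, where the implied constant may depend on everything except $\eta$. Bound the determinant by $\prod_i\sum_j|g_j(Z_i)|$. By \eqref{eq:barrier}, a path started at $(r,t)$ satisfies $\mathbb E[q\sum_j|g_j(Z)|]=O(R-r)$. Suppose that path $i$ violates $\mathcal G$ at time $s_{i'}$. Each other path with index below $k$ contributes a factor $O(\eta)$. By the Markov property, path $i$ contributes $O(\eta)$ times the probability that it is alive at time $s_{i'}$. If $i<k$, this probability is itself $O(\eta)$. Indeed, as a function of the starting point it solves a parabolic equation for $t>s_{i'}$ and vanishes at $r=R$, so it is smooth near $(R,s_i)$. This proves the estimate.

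On $\mathcal N\cap\mathcal G$ each path with index below $k$ starts to the right of all living paths. Thus the living paths are always ordered from right to left by their indices. If $\det(g_j(Z_i))\ne0$, then exactly one path ends in each $I_j$, and none ends at $r=R$. By the ordering, the exit time is then nondecreasing in $i$, so $Z_i\in I_i$. Hence $\det(g_j(Z_i))=\prod_ig_i(Z_i)$ on $\mathcal N\cap\mathcal G$.

Let $\mathcal N'$ and $\mathcal G'$ be the corresponding events for the paths $1,\dots,N$ alone, and put
\[
E_\eta=\mathbb E\Big[\prod_{i=1}^Nq_ig_i(Z_i)\,;\ \mathcal N'\cap\mathcal G'\Big].
\]
The same reasoning gives $\det(\psi_j(z_i))_{i,j=1}^N=E_\eta+O(\eta^k)$. We have $\mathcal N\cap\mathcal G\subset\mathcal N'\cap\mathcal G'$, and $g_i\ge0$ for $i\ge1$. Since path $0$ is independent of the others and $|\varphi|\le\Phi$, it follows that
\[
\big|\det(\psi_j(z_i))_{i,j=0}^N\big|\le\Psi(z_0)E_\eta+O(\eta^{k+1}).
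\]
Dividing by $\eta^k$ and letting $\eta\to0$ proves \eqref{eq:had}. By \eqref{eq:side} we conclude that $|D^+|\le C\tau D^*$ when $k\ge1$.

\emph{Step 5: the case $k=0$.}
Take $z_i=y_i$. All the $I_j$ lie in $\{t\le\tau/2\}$. So the integrand in \eqref{eq:KM} vanishes unless all $N+1$ paths stay in $(\rho,R)$ without meeting during $[\tau/2,\tau]$. We estimate the probability of this event.

Let $d=4L/N$, with $N$ so large that $d\le\lambda/(2B)$. Consider two independent unstopped paths at distance at most $d$, and let $Y_\sigma$ be their distance after an elapsed time $\sigma$. By It\^o's formula and the inequality $2\lambda/d^2-2B/d\ge\lambda/d^2$, the process $\exp(-\lambda\sigma/d^2-Y_\sigma/d)$, stopped when the paths meet, is a bounded submartingale. Hence the paths meet within time $2d^2/\lambda$ with probability at least $e^{-1}-e^{-2}>1/5$.

Among $N+1$ points of $(\rho,R)$ there are at least $N/2$ disjoint pairs of neighbors. Their gaps add up to at most $L$, so at least $N/4$ of these gaps are at most $d$. Disjoint pairs move independently. Given the past, the conditional probability of avoiding a meeting for a further time $2d^2/\lambda$ is therefore at most $(4/5)^{N/4}$. The interval $[\tau/2,\tau]$ contains $\lfloor\lambda\tau N^2/(64L^2)\rfloor$ such periods. For large $N$ we obtain
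\begin{equation}\label{eq:upper}
|D^+(y_0,\dots,y_N)|\le\|\varphi\|_\infty\,e^{B(N+1)}e^{-c_\tau N^3}.
\end{equation}

\emph{Step 6: interpolation.}
By \eqref{eq:lower} we can fix $N$, independently of $\Lc$, so that the right side of \eqref{eq:upper} is at most $\tau D^*$. The quantity $|D^+|$ is symmetric in its arguments and vanishes when two of them coincide. Thus $|D^+|\le C\tau D^*$ on all of $\Gamma^{N+1}$.

Choose $y_1,\dots,y_N$ with $|D(y_1,\dots,y_N)|\ge D^*/2$. Determine $w=\sum_{j=1}^N\xi_j\psi_j$ by the conditions $\ell_{y_i}w=\ell_{y_i}\psi_0$ for $1\le i\le N$. For every $y\in\Gamma$,
\[
|\ell_y(\psi_0-w)|=\frac{|D^+(y,y_1,\dots,y_N)|}{|D(y_1,\dots,y_N)|}\le C\tau .
\]
Together with \eqref{eq:barrier} and \eqref{eq:side}, this gives \eqref{eq:goal}. Finally, Cramer's rule and \eqref{eq:lower} give $|\xi_j|\le2\,N!\,C^Ne^{C_\tau N^2}=:A$.
\end{proof}

Because $N$ and $A$ do not depend on $\Lc$, we can pass to nonlinear equations by a fixed point argument of the kind used in \cite{FPZ95}.

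\begin{proposition}\label{prop:nonlin}
Let $G=G(\alpha,\beta,\gamma,s)$ be smooth on $\R^4$, with bounded derivatives of every positive order. Assume $G(0)=0$ and $\lambda\le G_\alpha\le\Lambda$. For every $\varphi\in C_c^\infty(\rho,R)$ there is $C_\varphi>0$ such that, for each $\tau\in(0,1]$, the equation
\begin{equation}\label{eq:rad}
w_t=G(w_{rr},w_r/r,w_r,w)
\end{equation}
has a solution $w\in C^\infty(Q)$ that satisfies $w(\cdot,0)=0$, $w(R,\cdot)=0$ and \eqref{eq:goal}.
\end{proposition}

\begin{proof}
Choose $B\ge1$ that bounds $|G_\beta|/\rho+|G_\gamma|$ and $|G_s|$ in the supremum norms, and take $C_\varphi$, $N$, $A$, $f_j$ from Proposition~\ref{prop:lin}.

For $\xi\in[-A,A]^N$, problem \eqref{eq:rad}, \eqref{eq:data} has a unique solution $w^\xi\in C^\infty(Q)$, with all derivatives bounded uniformly in $\xi$. This is classical in one space dimension \cite[Ch.~XIV]{Lie96}, and we only recall the a priori estimate. The derivative $w_t$ solves a linear uniformly parabolic equation with bounded coefficients and smooth data, so it is bounded in a H\"older norm. Solving \eqref{eq:rad} for $w_{rr}$ and interpolating gives a H\"older bound for $w_{rr}$, and Schauder estimates then apply. By compactness and uniqueness, $\xi\mapsto w^\xi$ is continuous into $C^\infty(Q)$.

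Write $G(\zeta)=\int_0^1\nabla G(\sigma\zeta)\,d\sigma\cdot\zeta$. This shows that $w^\xi_t=\Lc^\xi w^\xi$ for an operator $\Lc^\xi\in\mathcal A_\tau$ whose coefficients depend continuously on $\xi$ in $C^\infty(Q)$. Let $\Xi(\xi)$ be the set of those $\xi'\in[-A,A]^N$ for which the solution of $w_t=\Lc^\xi w$, with input $\xi'$ in \eqref{eq:data}, satisfies \eqref{eq:goal}. This set is convex, and it is nonempty by Proposition~\ref{prop:lin}. By Schauder estimates the graph of $\Xi$ is closed. Kakutani's theorem gives $\xi\in\Xi(\xi)$. For this $\xi$ the linear solution is $w^\xi$.
\end{proof}

\section{Approximate controllability of fully nonlinear equations}\label{sec:main}

We now return to system \eqref{eq:sys}. Isotropy is required only on the values $(D^2u,Du,u)$ that radial functions can take, and only up to a bounded error. For a unit vector $e\in\R^n$ put
\[
F_e(\alpha,\beta,\gamma,s):=F\big(\alpha\,e\otimes e+\beta(I-e\otimes e),\,\gamma e,\,s\big).
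\]
\begin{itemize}
\item[(H2)] The difference $F_e-F_{e'}$ is bounded on $\R^4$, uniformly over unit vectors $e,e'$.
\end{itemize}

\begin{example}\label{ex}
Assumption (H2) holds if $F$ is isotropic, that is, if $F(UMU^\top,Up,s)=F(M,p,s)$ for all orthogonal matrices $U$. The following operators satisfy (H1) and (H2):
\begin{itemize}
\item the Pucci operators $\mathcal M^+(M)=\sup_{\lambda I\le P\le\Lambda I}\tr(PM)$ and $\mathcal M^-(M)=-\mathcal M^+(-M)$;
\item more generally, every uniformly elliptic function of the eigenvalues of $M$ that vanishes at $0$, such as the smooth nonconvex operator $\tr(M+\arctan M)$;
\item any of these plus $f(|p|,s)$, where $f$ is Lipschitz and $f(0,0)=0$.
\end{itemize}
\end{example}

Let $\mathcal C_R$ be the space of functions $\chi\in C^\infty(\R)$ that vanish on $[R^2-\delta,\infty)$ for some $\delta>0$.

\begin{proposition}\label{prop:radial}
Assume (H1) and (H2). Let $O\subset\Omega$ be open, $x_0\in O$ and $R<\dist(x_0,\partial\Omega)$. Then $\chi(|\cdot-x_0|^2)\in\J(O)$ for every $\chi\in\mathcal C_R$.
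\end{proposition}

\begin{proof}
Write $r=|x-x_0|$, and choose $\rho<R/3$ with $\overline{B_{3\rho}(x_0)}\subset O$. The given function is the sum of an element of $C_c(O)$ and a function $\varphi(r)$ with $\varphi\in C_c^\infty(2\rho,R)$. By Proposition~\ref{prop:jumps}(i) and (ii), it suffices to treat $\varphi(r)$.

Mollify $F_{e_1}$ on $\R^4$ and subtract the value of the result at the origin. This gives a function $G$ as in Proposition~\ref{prop:nonlin} such that $G-F_e$ is bounded, uniformly in $e$. Hence there is $K_0$ such that every radial function $W$ satisfies
\begin{equation}\label{eq:FG}
|F[W]-G(W_{rr},W_r/r,W_r,W)|\le K_0
\end{equation}
at all points $x\ne x_0$ near which it is smooth.

For $\tau\in(0,1]$ take $w$ from Proposition~\ref{prop:nonlin}. Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ for $r\le4\rho/3$ and $\zeta=1$ for $r\ge5\rho/3$. Put $W=\zeta w$ for $\rho\le r\le R$, and $W=0$ elsewhere. Define
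\[
h=W_t-G(W_{rr},W_r/r,W_r,W)\ \text{ for }\rho<r<2\rho,\qquad h=0\ \text{ elsewhere}.
\]
Then $h$ is smooth and its spatial support lies in a compact subset of $O$. We have $W(0)=0$ and $\|W(\tau)-\varphi(r)\|\le C_\varphi\tau$. By \eqref{eq:FG}, $|W_t-F[W]-h|\le K_0$ away from the sphere $r=R$.

On that sphere $W$ has a corner, which we correct as follows. Let $\kappa(x)=-\vartheta(x)\,|r-R|$, where $\vartheta\in C_c^\infty(\Omega\setminus\{x_0\})$ equals $1$ near the sphere. For $g\in C_c^\infty(\Omega)$ put
\[
V^\pm=g+W\pm C_\varphi\tau\kappa .
\]
Away from the sphere, \eqref{eq:shift} gives $|V^\pm_t-F[V^\pm]-h|\le C_g$, where $C_g$ does not depend on $\tau$. On the sphere, the radial derivative of $V^+$ from the inside minus that from the outside equals $w_r(R,t)+2C_\varphi\tau$. This is positive by \eqref{eq:goal}, so no smooth function touches $V^+$ from below there. In the same way, none touches $V^-$ from above there. Thus
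\[
V^+_t\ge F[V^+]+h-C_g,\qquad V^-_t\le F[V^-]+h+C_g
\]
in the viscosity sense in all of $\Omega\times(0,\tau)$. Proposition~\ref{prop:comp} now gives, with a larger $C_g$,
\[
\|S(\tau,u_0,h)-u_0-\varphi(r)\|\le(1+e^K)\|u_0-g\|+C_g\tau .
\]
Choose first $g$ close to $u_0$, and then $\tau$ small. Finally, by \eqref{eq:lip}, we may cut off $h$ near $t=0$ and $t=\tau$ at the price of an arbitrarily small error.
\end{proof}

The next step uses the classical fact that a function is determined by its means over spheres with centers in an open set \cite[Ch.~VI]{CH62}. We include the short proof of the version that we need.

\begin{proposition}\label{prop:ball}
Under the assumptions of Proposition~\ref{prop:radial}, $C_c(B_R(x_0))\subset\J(O)$.
\end{proposition}

\begin{proof}
Let $U\subset O$ be a ball centered at $x_0$ such that $R<\dist(x,\partial\Omega)$ for all $x\in U$. By Propositions~\ref{prop:radial} and \ref{prop:jumps}(i), $\J(O)$ contains the closed linear span of the functions $\chi(|\cdot-x|^2)$ with $x\in U$ and $\chi\in\mathcal C_R$. Let $\mu$ be a finite signed measure on $\Omega$ that annihilates them. We claim that, for every polynomial $P$,
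\begin{equation}\label{eq:mom}
\int P(y)\,\chi(|y-x|^2)\,d\mu(y)=0\qquad\text{for all }x\in U,\ \chi\in\mathcal C_R .
\end{equation}
This holds for $P=1$. If it holds for $P$, then differentiation in $x_i$ gives
\[
\int P(y)(y_i-x_i)\,\chi'(|y-x|^2)\,d\mu(y)=0 .
\]
Differentiation maps $\mathcal C_R$ onto itself, so \eqref{eq:mom} holds for $y_iP(y)$. The claim follows by induction.

By the Weierstrass theorem, the measure $\chi(|\cdot-x_0|^2)\mu$ is zero for every $\chi\in\mathcal C_R$. Hence $\mu$ vanishes on $B_R(x_0)$, and the Hahn--Banach theorem completes the proof.
\end{proof}

We arrive at the main result.

\begin{theorem}\label{thm:main}
Assume (H1) and (H2). For every nonempty open set $\omega\subset\Omega$ and every $T>0$, system \eqref{eq:sys} is approximately controllable from $\omega$ in time $T$.
\end{theorem}

\begin{proof}
Let $O$ be the union of all open sets $U\subset\Omega$ with $C_c(U)\subset\J(\omega)$. By Proposition~\ref{prop:jumps}(ii), $O$ contains $\omega$. A partition of unity and Proposition~\ref{prop:jumps}(i) give $C_c(O)\subset\J(\omega)$. Hence $\J(O)\subset\J(\omega)$ by Proposition~\ref{prop:jumps}(iii).

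By Proposition~\ref{prop:ball}, the set $O$ therefore contains the ball of radius $\dist(x_0,\partial\Omega)$ around each of its points $x_0$. So $O$ is relatively closed in $\Omega$, and $O=\Omega$ by connectedness. Since $C_c(\Omega)$ is dense in $X$, we obtain $\J(\omega)=X$. Proposition~\ref{prop:jumps}(iv) finishes the proof.
\end{proof}

\section{Exact controllability and boundary inputs}\label{sec:exact}

In this section $\partial\Omega$ is smooth. Let $\bar u(t)=S(t,\bar u_0,0)$, $0\le t\le T$, be a target trajectory. We assume that $F$ is differentiable along its final part.
\begin{itemize}
\item[(H3)] There are $T_0\in(0,T)$ and $\theta\in(0,1]$ such that $\bar u\in C^{2,1}(\overline\Omega\times[T_0,T])$. There is a uniformly elliptic operator $\Pc y=\tr(aD^2y)+b\cdot Dy+cy$, with coefficients in $C^\infty(\overline\Omega\times[T_0,T])$, such that on this cylinder, for all $(M,p,s)$,
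\[
\big|F(D^2\bar u+M,D\bar u+p,\bar u+s)-F[\bar u]-\tr(aM)-b\cdot p-cs\big|\le C|(M,p,s)|^{1+\theta}.
\]
\end{itemize}
By (H1) it suffices to check the inequality for small $(M,p,s)$. In particular, (H3) holds in the following two cases:
\begin{itemize}
\item[(a)] $\bar u=0$, and near the origin $F$ differs from a linear function by $O(|(M,p,s)|^{1+\theta})$;
\item[(b)] $F$ is smooth, and $\bar u$ is smooth on $\overline\Omega\times[T_0,T]$.
\end{itemize}

\begin{theorem}\label{thm:exact}
Assume (H1), (H2) and (H3). For every nonempty open set $\omega\subset\Omega$ and every $u_0\in X$ there is $h\in C(\overline\Omega\times[0,T])$, supported in $\omega\times[0,T]$, such that $S(T,u_0,h)=\bar u(T)$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:main} brings the state close to $\bar u$. We remove the remaining error on a sequence of shrinking time intervals, as in \cite{LR95,LTT13}. Comparison takes the place of regularity estimates for the nonlinear equation.

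\emph{Step 1: the linear problem.}
Let $I=[t_1,t_1+\tau]\subset[T_0,T]$ with $\tau\le1$, and let $y_0\in C_c^\infty(\Omega)$. We claim that there is $y\in C^\infty(\overline\Omega\times I)$, vanishing on $\partial\Omega$, such that
\begin{equation}\label{eq:linnull}
y(t_1)=y_0,\qquad y(t_1+\tau)=0,\qquad\|y\|_{C^{2,1}}\le e^{C/\tau}\|y_0\|_{C^3},
\end{equation}
and such that $h:=y_t-\Pc y$ is supported in a fixed compact subset of $\omega$ and vanishes near the endpoints of $I$.

Take nonempty open sets $\omega_0\Subset\omega_1\Subset\omega$. We use the following result of Fursikov and Imanuvilov \cite{FI96}; see also \cite{FG06} for the dependence on time. On every subinterval of $[T_0,T]$ of length $\tau\le1$, the Dirichlet problem for $\partial_t-\Pc$ can be steered from any $z\in L^2(\Omega)$ to zero by an input supported in $\omega_0$, of $L^2$ norm at most $e^{C/\tau}\|z\|_{L^2}$.

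Let $Y$ be the solution with $Y(t_1)=y_0$ and no input. It is smooth, and $\|Y\|_{C^{2,1}}\le C\|y_0\|_{C^3}$ by Schauder estimates. Let $\hat y$ be the solution that equals $Y$ on the first third of $I$, is steered to zero on the second third, and vanishes on the last third. The difference $\hat y-Y$ solves the homogeneous equation outside $\overline{\omega_0}$ and vanishes near $t=t_1$. By local regularity up to $\partial\Omega$, it is smooth on $(\overline\Omega\setminus\omega_1)\times I$, with $C^{2,1}$ norm at most $e^{C/\tau}\|y_0\|$ there.

Let $\chi\in C_c^\infty(\omega)$ equal $1$ near $\overline{\omega_1}$. Let $\vartheta(t)$ be smooth, equal to $1$ on the first third of $I$ and to $0$ on the last, with $|\vartheta'|\le C/\tau$. Then $y=(1-\chi)\hat y+\chi\vartheta Y$ has the required properties.

\emph{Step 2: one correction.}
Suppose that $[t_0,t_0+2\tau]\subset[T_0,T]$, $\tau\le1$, and $\|u(t_0)-\bar u(t_0)\|\le\eps\le1$. Apply the zero input until $t_1=t_0+\tau$. During this time $v=u-\bar u$ satisfies $|v|\le e^K\eps$, vanishes on $\partial\Omega$, and obeys
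\[
\mathcal M^-(D^2v)-K(|Dv|+|v|)\le v_t\le\mathcal M^+(D^2v)+K(|Dv|+|v|)
\]
in the viscosity sense. The Krylov--Safonov estimate up to the boundary \cite{Wan92,CKS00} gives $\|v(t_1)\|_{C^\alpha(\overline\Omega)}\le C\eps/\tau$ for some fixed $\alpha\in(0,1)$.

Let $\sigma=\eps^{\theta/12}$. Replace $v(t_1)$ by zero within distance $2\sigma$ of $\partial\Omega$, and mollify at scale $\sigma$. This yields $y_0\in C_c^\infty(\Omega)$ with
\[
\|v(t_1)-y_0\|\le C\tau^{-1}\eps^{1+\alpha\theta/12},\qquad\|y_0\|_{C^3}\le C\sigma^{-3}\eps=C\eps^{1-\theta/4}.
\]
On $[t_1,t_1+\tau]$ apply the input $h$ from Step 1. By (H3) and \eqref{eq:linnull},
\[
|(\bar u+y)_t-F[\bar u+y]-h|\le C\|y\|_{C^{2,1}}^{1+\theta}\le e^{C/\tau}\eps^{1+\theta/2},
\]
because $(1-\theta/4)(1+\theta)\ge1+\theta/2$. With $\gamma=\alpha\theta/12$, Proposition~\ref{prop:comp} and \eqref{eq:linnull} give
\begin{equation}\label{eq:step}
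\|u(t_0+2\tau)-\bar u(t_0+2\tau)\|\le e^{C/\tau}\eps^{1+\gamma},\qquad\sup|h|\le e^{C/\tau}\eps^{1/2}.
\end{equation}

\emph{Step 3: iteration.}
Let $\delta=\min(1,T-T_0)$. Divide $[T-\delta,T)$ into consecutive intervals of lengths $2\tau_k=\delta/((k+1)(k+2))$, $k\ge0$. Put $\eps_k=\exp(-A(1+\gamma/2)^k)$. Since $1/\tau_k$ grows polynomially in $k$, we can fix $A>0$ so large that $e^{C/\tau_k}\eps_k^{1+\gamma}\le\eps_{k+1}$ for all $k$.

By Theorem~\ref{thm:main} we can achieve $\|u(T-\delta)-\bar u(T-\delta)\|\le\eps_0$. By \eqref{eq:step} and induction, the error at the start of the $k$-th interval is at most $\eps_k$. The input on that interval is bounded by $e^{C/\tau_k}\eps_k^{1/2}$, which tends to $0$. The concatenated input therefore extends continuously by $h(T)=0$. The corresponding solution is continuous on $\overline\Omega\times[0,T]$, so $u(T)=\bar u(T)$.
\end{proof}

\begin{corollary}
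Assume (H1) and (H2). Let $\Sigma\subset\partial\Omega$ be nonempty and relatively open, and let $T>0$, $\eps>0$ and $u_0,u_1\in X$. Then there is a continuous Dirichlet input, supported in $\Sigma\times[0,T]$, for which the solution of $u_t=F[u]$, $u(0)=u_0$, satisfies $\|u(T)-u_1\|\le\eps$. If $F$ is as in case (a), there is also such an input with $u(T)=0$.
\end{corollary}

\begin{proof}
Push a small part of $\Sigma$ outward. This gives a smooth bounded domain $\Omega'\supset\Omega$ such that $\partial\Omega\cap\Omega'\Subset\Sigma$ and $\omega:=\Omega'\setminus\overline\Omega$ is nonempty. Extend $u_0$ and $u_1$ by zero, and apply Theorem~\ref{thm:main} or Theorem~\ref{thm:exact} in $\Omega'$. The restriction of the solution to $\overline\Omega$ is the required trajectory, and its trace on $\partial\Omega$ is the input.
\end{proof}

\begin{remark}
For $\lambda<\Lambda$ the Pucci operators are not differentiable at the origin. For them we obtain approximate controllability to every state, but we do not prove exact null controllability. The smooth operator $\tr(M+\arctan M)$ of Example~\ref{ex} is covered by both theorems.
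\end{remark}

\section{Conclusions}

Isotropic fully nonlinear uniformly parabolic equations are globally approximately controllable in any time, from any open subset of the domain and, in smooth domains, from any open part of the boundary. They are globally null controllable as soon as the nonlinearity is differentiable at the origin with a H\"older remainder. In the proof of approximate controllability, comparison and a one-dimensional determinant estimate replace Carleman estimates and unique continuation.

Two questions are left open. The first is whether (H2) can be dropped. We used it only to obtain solutions that depend on the distance to a point, and a substitute for these would be needed. The second is exact null controllability of the Pucci equations from an interior set. This seems to require much better bounds on the inputs than our successive enlargement provides.

\end{document}
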